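\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sN}{\mathsf{N}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Optimal Subspace Embeddings from Single-Vector Guarantees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A random matrix that preserves the norm of each fixed vector with failure probability $e^{-Cd}$ also preserves a $d$-dimensional subspace. We show that for a matrix with i.i.d.\ isotropic rows, failure probability $O(1/d)$ is already enough, at the optimal dimension $m=O(d/\varepsilon^2)$, as long as no row is too long on the subspace. More generally, for every distribution of the rows we determine the moments of order $q\in[\log d,m]$ of the embedding error, up to absolute constants. Thus the logarithmic factor in matrix Chernoff bounds is needed for such a matrix only when a single direction needs it.

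These results follow from a two-sided estimate for the norm of a sum of i.i.d.\ random matrices of bounded rank. Its upper bound also gives the rate $\sqrt{d/m}$ for covariance estimation of bounded vectors with $2+\gamma$ moments, a weak-variance bound for Gaussian series with low-rank coefficients, and a short new proof of the recently settled Nelson--Nguyen conjecture. The proof works in Poisson Fock space. Its main new ingredient is a weighted Cauchy--Schwarz inequality whose weights are stable under the removal of one term.
\end{abstract}

\maketitle

\section{Introduction}

Many fast algorithms for regression and low-rank approximation begin by compressing a tall matrix with a random linear map (see \cite{Woo14} for a survey). Their analysis rests on the following property.

\begin{definition}
Let $U\in\R^{n\times d}$ have orthonormal columns. A matrix $\Pi\in\R^{m\times n}$ is an \emph{$\varepsilon$-subspace embedding} for $U$ if $\|(\Pi U)^\top\Pi U-I\|\le\varepsilon$, that is, if $|\|\Pi Ux\|^2-1|\le\varepsilon$ for all unit vectors $x\in\R^d$.
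\end{definition}

Gaussian matrices achieve this with the optimal number of rows, $m=O(d/\varepsilon^2)$. For matrices that are faster to apply, it is usually easy to show that one fixed vector is preserved. This is the Johnson--Lindenstrauss (JL) property. The hard part is to pass from one vector to a subspace, and both standard ways of doing so are lossy. A net argument needs the JL property with failure probability $e^{-Cd}$, which fast matrices often lack. Matrix Chernoff bounds \cite{Rud99,Tro15} apply very generally, but need $m$ of order $d\log(d)/\varepsilon^2$.

The extra logarithm is sometimes real, as the coupon collector problem shows for row sampling. When it is not, removing it has required a separate analysis of each model. For sparse matrices, Nelson and Nguyen \cite{NN13} conjectured that $O(d/\varepsilon^2)$ rows and $O(\log(d)/\varepsilon)$ non-zeros per column suffice. Chenakkod, Derezi\'nski and Dong \cite{CDD24} proved this up to polylogarithmic factors in the sparsity, and Heidary \cite{Hei26} recently proved it in full. The conjectured sparsity is exactly the one that gives the JL property with failure probability $1/\mathrm{poly}(d)$ \cite{KN14}. Likewise, the coupon collector obstruction is visible on a single coordinate vector at this probability level. One is led to ask:

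\smallskip
\emph{Does the JL property with failure probability $1/\mathrm{poly}(d)$ imply a subspace embedding of optimal dimension?}
\smallskip

We show that it does for every matrix with i.i.d.\ isotropic rows that are not too long on the subspace.

\begin{theorem}[JL implies subspace embedding]\label{t:jl}
Let $d\ge2$, and let $\Pi$ have rows $a_1^\top/\sqrt m,\dots,a_m^\top/\sqrt m$ with i.i.d.\ vectors $a_i$. Suppose that $b=U^\top a_1$ satisfies $\E bb^\top=I$ and $\|b\|^2\le Kd$ almost surely. Let $\varepsilon\in(0,1)$, $\delta\in(0,1/d]$ and $m\ge\max\{Kd/\varepsilon^2,\,2+\log(1/\delta)\}$. If
\[
\Pb\big(\big|\|\Pi Ux\|^2-1\big|>\varepsilon\big)\le\delta/30\qquad\text{for each unit vector }x\in\R^d,
\]
then $\Pi$ is a $C\varepsilon$-subspace embedding for $U$ with probability at least $1-\delta$.
\end{theorem}

Here and below, $C$ and $c$ are positive absolute constants. Nothing is assumed about the dependence between the entries of a row. For example, leverage score sampling satisfies the hypotheses on $b$ with $K=1$. So it embeds a given subspace with $O(d/\varepsilon^2)$ samples and failure probability $O(1/d)$ exactly when it does so for each vector separately.

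Theorem~\ref{t:jl} comes from a general fact about random matrices. Write $\|Y\|_{L_q}=(\E\|Y\|^q)^{1/q}$, where $\|\cdot\|$ is the Euclidean or operator norm.

\begin{theorem}[Norm of a sum of low-rank matrices]\label{t:iid}
Let $Z_1,\dots,Z_m$ be i.i.d.\ random $d\times d$ matrices of rank at most $r$, and let $X=\sum_i(Z_i-\E Z_i)$. For an even integer $q$ with $\max\{2,\log d\}\le q\le m$, set
\[
B=\sup_{\|x\|=1}\|Xx\|_{L_q}+\sup_{\|x\|=1}\|X^\top x\|_{L_q}+\Big\|\max_i\|Z_i-\E Z_i\|\Big\|_{L_q}.
\]
Then $cB\le\|X\|_{L_q}\le CrB$.
\end{theorem}

Thus, for bounded rank, the norm of the sum is governed by its action on the worst \emph{fixed} vector and by its largest summand. This is a basis-free analogue of Seginer's theorem \cite{Seg00}, which compares the norm of a matrix with i.i.d.\ entries to its longest row and column. The constant must depend on $r$ (Remark~\ref{r:rank}).

\section{Related Work}

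\emph{Sparse and structured embeddings.} Cohen \cite{Coh16} obtained the conjectured sparsity with $O(d\log(d)/\varepsilon^2)$ rows. The optimal dimension was reached in \cite{CDDR24}, and the sparsity was then reduced in \cite{CDD24,CDD25}. Tropp \cite{Tro26} treated the lower spectral edge, and Tikhomirov \cite{Tik26} treated the upper edge up to $\log\log$ factors. Sharp results for Khatri--Rao and Hadamard sketches appear in \cite{BM26,Yan26}. All of these embedding results concern specific distributions. Closest to our method is Heidary's proof \cite{Hei26} of the Nelson--Nguyen conjecture. It represents the entries by multiplication operators on a tensor product, and bounds the contribution of $\ell$ occupied sites additively in $d$ and $\ell$. We follow this plan, but we need estimates that use nothing about the distribution.

\emph{Matrix concentration.} The matrix Bernstein inequality determines the norm of an independent sum up to logarithmic factors \cite{Tro15}. Bandeira and van Handel \cite{BvH16} removed them for Gaussian matrices with independent entries. Intrinsic freeness \cite{BBvH23} and universality \cite{BvH24} remove them from the leading term in much greater generality. However, their error terms multiply powers of $\log d$ by the norm of the covariance of all entries, or by the size of the largest summand. These terms can dominate when $m$ is of order $d$.

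\emph{Covariance estimation.} Logarithm-free bounds are known for log-concave vectors \cite{ALPT10}, under tail assumptions on all projections \cite{SV13}, and under moment assumptions on one-dimensional marginals \cite{MP14,Tik18}. These are sufficient conditions, whereas Theorem~\ref{t:sketch} below is two-sided.

\section{Main Results}

We now give the full versions of our results, followed by three consequences.

\subsection{Sketches with i.i.d.\ rows}
Let $b_1,\dots,b_m$ be independent copies of a random vector $b\in\R^d$ with $\E bb^\top=I$. In the setting of Theorem~\ref{t:jl}, $b_i=U^\top a_i$, and $\widehat\Sigma=\frac1m\sum_ib_ib_i^\top$ equals $(\Pi U)^\top\Pi U$. Define
\[
J_q=\sup_{\|x\|=1}\big\|\ip{x}{\widehat\Sigma x}-1\big\|_{L_q},\qquad
\sigma^2=\frac1m\big\|\E\|b\|^2bb^\top\big\|,\qquad
R_q=\frac1m\Big\|\max_i\|b_i\|^2\Big\|_{L_q}.
\]

\begin{theorem}[Characterization of the embedding error]\label{t:sketch}
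Let $d\ge2$, let $q$ be an even integer with $\log d\le q\le m$, and suppose $\E\|b\|^{2q}<\infty$. Then
\[
c\,(J_q+\sigma+R_q)\le\|\widehat\Sigma-I\|_{L_q}\le C\,(J_q+\sigma+R_q).
\]
\end{theorem}

The quantity $J_q$ is the JL moment of \cite{KN14} restricted to the subspace, and $\|\widehat\Sigma-I\|_{L_q}$ is the subspace embedding moment of \cite{CNW16}. The other two terms carry no logarithm: if $\|b\|^2\le Kd$, then $\sigma^2$ and $R_q$ are at most $Kd/m$.

\subsection{Sums of independent low-rank matrices}
All of our upper bounds follow from the next theorem, in which the summands need not be identically distributed.

\begin{theorem}[Upper bound]\label{t:main}
Let $Z_1,\dots,Z_m$ be independent random $d\times d$ matrices of rank at most $r$, and let $q\ge\max\{2,\log d\}$ be an even integer. Let $W>0$ and $\bar Z_i=Z_i\mathbf 1\{\|Z_i\|\le eW\}$. Suppose that for all unit vectors $x,y$ and integers $k$ in the stated ranges,
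\begin{align}
\E\max_i\|Z_i\|^q&\le W^q,\tag{W1}\\
\max\Big\{\sum_i\E\|\bar Z_ix\|^{2k},\ \sum_i\E\|\bar Z_i^\top x\|^{2k}\Big\}&\le q\,(kW^2/q)^k\qquad(1\le k\le q/2),\tag{W2}\\
\sum_i\E|\ip{y}{\bar Z_ix}|^k&\le q\,(kW/q)^k\qquad(2\le k\le q).\tag{W3}
\end{align}
Then $\|\sum_i(Z_i-\E Z_i)\|_{L_q}\le CrW$.
\end{theorem}

The case $k=1$ of (W2) bounds the usual matrix variance by $W^2$. Condition (W3) is the scalar Bernstein condition at confidence level $e^{-q}$.

\subsection{Consequences}
The first consequence is the Gaussian rate of covariance estimation under very weak assumptions.

\begin{corollary}[Heavy-tailed covariance estimation]\label{c:cov}
Suppose that $\E bb^\top=I$, that $\|b\|^2\le Kd$ almost surely, and that $\E|\ip bx|^{2+2\gamma}\le L$ for some $\gamma\in(0,1]$ and all unit $x$. Then for every $m\ge1$,
\[
\E\|\widehat\Sigma-I\|\le\frac{C\sqrt L}{\gamma}\Big(\sqrt{\frac{Kd}m}+\frac{Kd}m\Big).
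\]
\end{corollary}

The bound of Tikhomirov \cite{Tik18} gives this rate when more than four moments are bounded. With fewer moments it gives a smaller power of $d/m$ or an extra factor $\log^4(m/d)$.

\begin{corollary}[Gaussian series]\label{c:gauss}
Let $G=\sum_ig_iA_i$, where the $g_i$ are independent standard Gaussians and the $A_i$ are fixed $d\times d$ matrices of rank at most $r$. Put
\[
\sigma_G^2=\max\Big\{\Big\|\sum_iA_iA_i^\top\Big\|,\Big\|\sum_iA_i^\top A_i\Big\|\Big\},\qquad
\sigma_*^2=\sup_{\|x\|=\|y\|=1}\sum_i\ip y{A_ix}^2.
\]
Then $\E\|G\|\le Cr\big(\sigma_G+\sigma_*\sqrt{\log 2d}\big)$.
\end{corollary}

When each $A_i$ is supported on a single entry, this is the bound of \cite{BvH16} up to the constant.

\begin{remark}\label{r:rank}
Without a restriction on the rank, such a bound is false \cite{BBvH23}. Let $G$ be the sum of $n$ independent normalized $N\times N$ GOE matrices acting on different factors of $(\R^N)^{\otimes n}$. Then $\E\|G\|$ has order $n$, while $\sigma_G=O(\sqrt n)$, and $\sigma_*\sqrt{\log d}\to0$ as $N\to\infty$.
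\end{remark}

Finally, consider the OSNAP matrix of \cite{NN13,CDD24}. For $s$ dividing $m$, each column of $S\in\R^{m\times n}$ is split into $s$ equal blocks. Each block independently receives one random sign in a uniformly random position, and $\Pi=S/\sqrt s$. The next statement is due to Heidary \cite{Hei26}. We include it to show that Theorem~\ref{t:main} reduces it to elementary moment estimates.

\begin{corollary}[Nelson--Nguyen bound]\label{c:nn}
Let $\varepsilon,\delta\in(0,1/2)$. If $m\ge C(d+\log(1/\delta))/\varepsilon^2$ and $s\ge C\log(d/\delta)/\varepsilon$, then for every $U$ the OSNAP matrix is an $\varepsilon$-subspace embedding with probability at least $1-\delta$.
\end{corollary}

\subsection{Outline of the paper}
Section~\ref{s:ideas} explains the method and Section~\ref{s:prelim} collects standard facts. Theorem~\ref{t:main} is proved in Section~\ref{s:main}. Theorems~\ref{t:jl}, \ref{t:iid} and~\ref{t:sketch} are derived in Section~\ref{s:iid}, and the corollaries in Section~\ref{s:cor}.

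\subsection{Notation}
We write $\preceq$ for the positive semidefinite order, $\ip AB=\Tr(A^\top B)$, and $\|h\|_Q^2=\ip h{Qh}$. A \emph{configuration} is a finite list $M=(Z_1,\dots,Z_\ell)$ of symmetric $d\times d$ matrices of rank at most $r$. Its length is $|M|$ and its sum is $N_M=\sum_aZ_a$. The list $M+Z$ is obtained by appending $Z$, and $M\setminus a$ by deleting the $a$-th entry. All functions of configurations are invariant under reordering.

\section{Main Ideas}\label{s:ideas}

After standard reductions, $X$ is the sum of the points of a Poisson process of symmetric matrices, and $W=1$. We must bound $\E\|X^qv\|^2$ for a fixed vector $v$. The chaos expansion encodes $X^tv$ by a vector-valued function $\psi$ on configurations of length at most $t$. Multiplying by $X$ then adds a point, removes a point, or multiplies $\psi(M)$ by $N_M$. So only $q$ summands interact at any time.

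\smallskip
\textbf{Where the logarithm comes from.} Adding a point produces a sum $\sum_{a}Z_a\psi(M\setminus a)$ of up to $q$ vectors. The Cauchy--Schwarz inequality bounds its squared norm by $q$ times the sum of the squared norms. This gives the factor $\sqrt{\log d}$ in the usual bounds. It is wasteful unless the ranges of the $Z_a$ nearly coincide.

\smallskip
\textbf{Key technique: a stable Cauchy--Schwarz inequality.} We replace the scalar $q$ by a matrix $Q_M\succeq I$ that is large only in crowded directions, with $\Tr(Q_M-I)\le q/2$. To integrate over the new point $Z$, we need $Q_M$ to be almost independent of $Z$. We get both properties by taking $Q_M$ to maximize a concave function with a log-determinant barrier. The cost of adding a point becomes
\[
\int\|Zx\|^2\,d\nu+\int\ip{Zx}{(Q_M-I)Zx}\,d\nu,
\]
where $\nu$ is the intensity. The first term is the matrix variance. The second is at most $q/2$ times the variance of $\ip y{Xx}$ for \emph{fixed} unit vectors $x,y$. The concave function is a regularized relative of the one behind Tyler's estimator \cite{Tyl87}, and the barrier plays a role similar to that in \cite{BSS12}.

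\smallskip
\textbf{Key technique: weights for rare configurations.} The norm of $N_M$ can be as large as $q$, but such configurations should be hard to reach. We prove this with a weighted norm. The weight $\omega_\lambda(M)$ is a $\lambda$-th moment of the quadratic forms of the points of $M$ at a random Gaussian direction, in the spirit of PAC-Bayesian arguments such as \cite{Oli16}. Being an average over fixed directions, it grows under adding a point in a way that single-vector information controls. Since $M$ spans only $rq$ dimensions, it also detects $\|N_M\|$. Lowering $\lambda$ by two at each step then pays for the multiplication by $N_M$.

\section{Preliminaries}\label{s:prelim}

\subsection{Independent sums}
We use symmetrization and L\'evy's inequalities \cite[Lemma 6.3 and Proposition 2.3]{LT91}. The latter state that for independent symmetric random vectors $T_i$, both $\Pb(\max_i\|T_i\|>t)$ and $\Pb(\max_j\|\sum_{i\le j}T_i\|>t)$ are at most $2\Pb(\|\sum_iT_i\|>t)$. We also need the easy half of Lata\l a's moment estimate \cite{Lat97}.

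\begin{lemma}\label{l:scalar}
Let $q\le m$ be even, and let $\zeta_1,\dots,\zeta_m$ be i.i.d.\ real random variables with sum $S$.
\begin{enumerate}
\item[(i)] If $\zeta_1\ge0$, then $m\E\zeta_1^k\le q(4k\|S\|_{L_{q/2}}/q)^k$ for $1\le k\le q/2$.
\item[(ii)] If $\zeta_1$ is symmetric, then $m\E|\zeta_1|^k\le q(4k\|S\|_{L_q}/q)^k$ for $2\le k\le q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n=\lfloor q/(2k)\rfloor$ in case (i) and $n=\lfloor q/k\rfloor$ in case (ii). Form $n$ disjoint groups of $\lfloor m/n\rfloor\ge m/q$ variables, with sums $S_1,\dots,S_n$. Discarding the other variables does not increase the moments of $S$. In both cases $\E|S_j|^k\ge(m/q)\E|\zeta_1|^k$. By the AM--GM inequality and independence,
\[
\Big\|\sum_j|S_j|\Big\|_{L_{nk}}\ge n\big((m/q)\,\E|\zeta_1|^k\big)^{1/k}.
\]
This proves (i), as $n\ge q/(4k)$. In case (ii), given their absolute values, the $S_j$ are all non-negative with probability at least $2^{-n}$. So the absolute values can be removed at the cost of a factor $2$, and $n\ge q/(2k)$.
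\end{proof}

\subsection{Poisson Fock space}\label{s:fock}
Let $\nu$ be a finite measure on a bounded set of symmetric matrices of rank at most $r$, with $\int Z\,d\nu=0$. Let $\eta$ be a Poisson process with intensity $\nu$, and let $X$ be the sum of its points. Write $\int\cdot\,dM$ for $\sum_{\ell\ge0}\frac1{\ell!}\int\cdot\,d\nu^{\ell}$. Then for non-negative or integrable $f$,
\begin{equation}\label{e:mecke}
\int\sum_{a=1}^{|M|}f(Z_a,M\setminus a)\,dM=\iint f(Z,M)\,d\nu(Z)\,dM.
\end{equation}
For an $\R^d$-valued function $F$ of $\eta$, let $\nabla_ZF=F(\eta+\delta_Z)-F(\eta)$ and $\nabla_M=\nabla_{Z_1}\cdots\nabla_{Z_\ell}$. The \emph{kernel} of $F$ is $\psi_F(M)=\E\nabla_MF$. For square integrable $F$, the Fock space isometry \cite[Theorem 1.1]{LP11} states that
\begin{equation}\label{e:iso}
\E\|F\|^2=\int\|\psi_F(M)\|^2\,dM.
\end{equation}
Define three operators on kernels:
\[
(\sA\psi)(M)=\sum_aZ_a\psi(M\setminus a),\quad
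(\sA^*\psi)(M)=\int Z\psi(M+Z)\,d\nu(Z),\quad
(\sN\psi)(M)=N_M\psi(M).
\]
By \eqref{e:mecke}, $\sA$ and $\sA^*$ are adjoint. If $F$ is a polynomial in $X$ applied to a fixed vector, then
\begin{equation}\label{e:product}
\psi_{XF}=(\sA+\sA^*+\sN)\psi_F.
\end{equation}
Indeed, $\nabla_Z(XF)=X\nabla_ZF+ZF+Z\nabla_ZF$, so by induction
\[
\nabla_M(XF)=X\nabla_MF+\sum_aZ_a(\nabla_{M\setminus a}F+\nabla_MF).
\]
Now take expectations. The Mecke formula \cite[Theorem 4.1]{LP17} and $\int Z\,d\nu=0$ give $\E[X\nabla_MF]=\int Z\,\E[\nabla_Z\nabla_MF]\,d\nu(Z)$.

\section{Full Proof of Theorem \ref{t:main}}\label{s:main}

The proof has four parts.
\begin{itemize}
\item Section~\ref{s:reduce} reduces the theorem to a moment bound for Poisson sums.
\item Section~\ref{s:moments} proves this bound from two lemmas.
\item Section~\ref{s:cs} proves the stable Cauchy--Schwarz inequality.
\item Section~\ref{s:weights} constructs the weights.
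\end{itemize}

\subsection{Reducing to a Poisson sum}\label{s:reduce}

\begin{proposition}[Moments of a Poisson sum]\label{p:core}
Let $\nu$ and $X$ be as in Section~\ref{s:fock}, and let $q\ge2$ be an integer. Suppose that $\|Z\|\le1$ $\nu$-almost everywhere, and that for all $\|x\|,\|y\|\le1$ and integers $k$,
\begin{equation}\label{e:hyp}
\int\|Zx\|^{2k}d\nu\le q(k/q)^k\quad(k\ge1),\qquad
\int|\ip y{Zx}|^kd\nu\le q(k/q)^k\quad(k\ge2).
\end{equation}
Then $\E\|X^qv\|^2\le(Cr)^{2q}$ for every unit vector $v$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\theta_i$ be independent random signs and $\zeta_i=\|Z_i-\bar Z_i\|$. By symmetrization,
\[
\Big\|\sum_i(Z_i-\E Z_i)\Big\|_{L_q}\le2\Big\|\sum_i\theta_i\bar Z_i\Big\|_{L_q}+2\Big\|\sum_i\zeta_i\Big\|_{L_q}.
\]

We first bound the second term. Let $n$ be the number of non-zero $\zeta_i$. By (W1), $\Pb(n\ge1)\le e^{-q}$. Hence $\sum_i\Pb(\zeta_i\ne0)\le2e^{-q}$, which gives $\E(1+n)^q\le\E e^{qn}\le e^2$. Restricting to the events on which only one $\zeta_i$ is non-zero also gives $(1-e^{-q})\sum_i\E\zeta_i^q\le W^q$. By H\"older's inequality and independence,
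\[
\E\Big(\sum_i\zeta_i\Big)^q\le\E\Big[n^{q-1}\sum_i\zeta_i^q\Big]\le\E(1+n)^q\sum_i\E\zeta_i^q\le2e^2W^q.
\]

For the first term, set
\[
H_i=\frac{\theta_i}{4W}\begin{pmatrix}0&\bar Z_i\\ \bar Z_i^\top&0\end{pmatrix},\qquad\nu=\sum_i\mathrm{Law}(H_i).
\]
These symmetric matrices have mean zero, rank at most $2r$, and norm at most $1$. Since $\|\bar Z_i\|\le eW$, the top cases of (W2) and (W3) show that their left sides are at most $q(eW)^{2k}$ for $k>q/2$ and $q(eW)^k$ for $k>q$, respectively. Thus (W2) and (W3) hold with $4W$ in place of $W$ and no upper limit on $k$. Minkowski's inequality in $L_k(\nu)$, applied to the two blocks, now gives \eqref{e:hyp}.

Realize the Poisson sum as $X=\sum_i\sum_{j\le n_i}H_{ij}$. Here the $n_i$ are Poisson variables with mean $1$, the $H_{ij}$ are copies of $H_i$, and all are independent. Then $\E[X\mid(H_{i1})_i]=(1-1/e)\sum_iH_{i1}$. By Jensen's inequality, and Proposition~\ref{p:core} summed over an orthonormal basis,
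\[
(1-1/e)\Big\|\sum_iH_i\Big\|_{L_q}\le\big(\E\Tr X^{2q}\big)^{1/2q}\le(2d)^{1/2q}\,Cr.
\]
Finally, $(2d)^{1/2q}\le2$ and $\|\sum_i\theta_i\bar Z_i\|=4W\|\sum_iH_i\|$.
\end{proof}

\subsection{Controlling the moments of the Poisson sum}\label{s:moments}
The first lemma is deterministic.

\begin{lemma}[Stable Cauchy--Schwarz inequality]\label{l:cs}
To every configuration $M=(Z_1,\dots,Z_\ell)$ one can measurably assign a matrix $Q_M\succeq I$ such that:
\begin{enumerate}
\item[(i)] $\Tr(Q_M-I)\le\ell/2$;
\item[(ii)] $\|\sum_ah_a\|^2\le2r\sum_a\|h_a\|_{Q_M}^2$ whenever each $h_a$ lies in the range of $Z_a$;
\item[(iii)] $Q_{M+Z}\preceq2Q_M$ for every symmetric $Z$ of rank at most $r$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Weights]\label{l:w}
Under the hypotheses of Proposition~\ref{p:core}, there are weights $\omega_\lambda(M)\ge1$, defined for $|M|\le q$ and integers $\lambda\in[q,3q]$. They are non-decreasing in $\lambda$, satisfy $\omega_\lambda(\emptyset)=1$, and have the following properties.
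\begin{enumerate}
\item[(a)] If $|M|<q$, then $\omega_\lambda(M+Z)\ge e^{-3}\omega_\lambda(M)$.
\item[(b)] If $|M|<q$, then $\omega_\lambda(M+Z)\le2(1+\Delta(Z))\,\omega_\lambda(M)$ for $\nu$-almost every $Z$, where $\Delta\ge0$ depends on $M,\lambda$ and satisfies $\int\Delta^2d\nu\le q$.
\item[(c)] If $\lambda\ge q+2$, then $\|N_M\|^2\omega_{\lambda-2}(M)\le(Cr)^2\omega_\lambda(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:core}]
For a positive weight $\omega$, write $\|\psi\|_\omega^2=\int\|\psi(M)\|^2\omega(M)\,dM$. Let $\psi$ be supported on configurations of length less than $q$. Parts (ii) and (iii) of Lemma~\ref{l:cs} give
\[
\|(\sA\psi)(M)\|^2\le4r\sum_a\|Z_a\psi(M\setminus a)\|_{Q_{M\setminus a}}^2.
\]
Hence, by \eqref{e:mecke},
\begin{equation}\label{e:create}
\|\sA\psi\|_\omega^2\le4r\iint\|Z\psi(M)\|_{Q_M}^2\,\omega(M+Z)\,d\nu(Z)\,dM.
\end{equation}

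Fix $M$ with $|M|<q$ and a unit vector $x$. Diagonalize $Q_M-I=\sum_j\kappa_jy_jy_j^\top$, where $\kappa_j\ge0$ and $\sum_j\kappa_j\le q/2$. Put
\[
h(Z)=\|Zx\|_{Q_M}^2=\|Zx\|^2+\sum_j\kappa_j\ip{y_j}{Zx}^2.
\]
By \eqref{e:hyp} and Minkowski's inequality,
\[
\int h\,d\nu\le1+\frac q2\cdot\frac4q=3,\qquad
\|h\|_{L_2(\nu)}\le\frac2{\sqrt q}+\frac q2\cdot\frac{16}{q^{3/2}}=\frac{10}{\sqrt q}.
\]
In particular $\int h(1+\Delta)\,d\nu\le13$ for the function $\Delta$ of Lemma~\ref{l:w}. Inserting parts (b) and (a) of that lemma into \eqref{e:create}, respectively, we get
\begin{equation}\label{e:A}
\|\sA\psi\|_{\omega_\lambda}^2\le104\,r\,\|\psi\|_{\omega_\lambda}^2,\qquad
\|\sA\psi\|_{1/\omega_\lambda}^2\le12e^3r\,\|\psi\|_{1/\omega_\lambda}^2.
\end{equation}
The norms with weights $\omega_\lambda$ and $1/\omega_\lambda$ are dual, and $\sA^*$ lowers the length. So the second bound in \eqref{e:A} implies $\|\sA^*\psi\|_{\omega_\lambda}^2\le12e^3r\|\psi\|_{\omega_\lambda}^2$. Part (c) says that $\|\sN\psi\|_{\omega_{\lambda-2}}\le Cr\|\psi\|_{\omega_\lambda}$. Since $\omega_{\lambda-2}\le\omega_\lambda$, we conclude that
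\begin{equation}\label{e:step}
\|(\sA+\sA^*+\sN)\psi\|_{\omega_{\lambda-2}}\le Cr\,\|\psi\|_{\omega_\lambda}\qquad(q+2\le\lambda\le3q).
\end{equation}

Let $\psi_t$ be the kernel of $X^tv$. Then $\psi_0$ equals $v$ at the empty configuration and vanishes elsewhere. By \eqref{e:product}, $\psi_{t+1}=(\sA+\sA^*+\sN)\psi_t$, so $\psi_t$ is supported on lengths at most $t$. Apply \eqref{e:step} to $\psi_t$ with $\lambda=3q-2t$, for $t=0,\dots,q-1$. Using \eqref{e:iso} and $\omega_q\ge1$,
\[
\E\|X^qv\|^2\le\|\psi_q\|_{\omega_q}^2\le(Cr)^{2q}\|\psi_0\|_{\omega_{3q}}^2=(Cr)^{2q}.\qedhere
\]
\end{proof}

\subsection{Proving the stable Cauchy--Schwarz inequality}\label{s:cs}

\begin{proof}[Proof of Lemma~\ref{l:cs}]
Zero matrices in $M$ can be ignored. Let the columns of $V_a$ be an orthonormal basis of the range of $Z_a$. On positive definite matrices $Q$, consider
\[
F_M(Q)=\sum_a\log\det(V_a^\top QV_a)+2r\,(\log\det Q-\Tr Q).
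\]
This function is strictly concave. It tends to $-\infty$ when an eigenvalue of $Q$ tends to $0$ or $\infty$. So it has a unique maximizer $Q_M$, which depends measurably on $M$.

The gradient of the $a$-th term is $B_a(Q)=V_a(V_a^\top QV_a)^{-1}V_a^\top\succeq0$. It satisfies $\ip{B_a(Q)}Q=\operatorname{rank}Z_a\le r$. At the maximizer,
\begin{equation}\label{e:opt}
\sum_aB_a(Q_M)=2r\,(I-Q_M^{-1}).
\end{equation}
The left side is positive semidefinite, so $Q_M\succeq I$. Taking the inner product of \eqref{e:opt} with $Q_M$ proves (i).

For (ii), write $h_a=V_ac_a$ and let $z$ be a unit vector. By Cauchy--Schwarz,
\[
\ip z{h_a}=\ip{V_a^\top z}{c_a}\le\ip z{B_a(Q_M)z}^{1/2}\,\|h_a\|_{Q_M}.
\]
Sum over $a$ and apply Cauchy--Schwarz again. By \eqref{e:opt}, $\sum_a\ip z{B_a(Q_M)z}\le2r$, which proves (ii).

For (iii), let $Q=Q_M$ and $Q'=Q_{M+Z}$. Let $B$ be the gradient at $Q'$ of the term corresponding to $Z$. Then $\nabla F_M(Q)=0$ and $\nabla F_M(Q')=-B$. The function $F_M-2r\log\det$ is concave, so monotonicity of its gradient gives
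\[
2r\,\ip{Q^{-1}-Q'^{-1}}{Q'-Q}\le\ip B{Q'-Q}\le\ip B{Q'}\le r.
\]
The left side equals $2r\sum_j(\mu_j+\mu_j^{-1}-2)$, where $\mu_j$ are the eigenvalues of $Q^{-1/2}Q'Q^{-1/2}$. Each term is non-negative, so $\mu_j+\mu_j^{-1}\le5/2$ for all $j$. Hence $\mu_j\le2$.
\end{proof}

\subsection{Constructing the weights}\label{s:weights}

\begin{proof}[Proof of Lemma~\ref{l:w}]
Let $\varphi$ be a standard Gaussian vector in $\R^d$. Let $P_M$ be the orthogonal projection onto the sum of the ranges of the matrices in $M$; it has rank at most $rq$. With $c_0=1/100$, define
\[
D_M=rq+\|P_M\varphi\|^2,\qquad
Y_M=1+\frac{c_0}{D_M}\sum_a|\ip\varphi{Z_a\varphi}|,\qquad
\omega_\lambda(M)=\E Y_M^\lambda.
\]
Since $Y_M\ge1$ and $Y_\emptyset=1$, only (a)--(c) need proof. Note that $D_M$ and $Y_M$ depend only on $P_M\varphi$, which is independent of $g=(I-P_M)\varphi$.

(a) We have $D_{M+Z}=D_M+\chi$, where $\chi=\|(P_{M+Z}-P_M)\varphi\|^2$ depends only on $g$ and has mean at most $r$. Therefore
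\[
Y_{M+Z}\ge Y_M\,D_M/D_{M+Z}\ge Y_M\,e^{-\chi/(rq)}.
\]
By independence and Jensen's inequality, $\omega_\lambda(M+Z)\ge\omega_\lambda(M)\,\E e^{-3\chi/r}\ge e^{-3}\omega_\lambda(M)$.

(b) Since $D_{M+Z}\ge D_M$ and $Y_M\ge1$,
\[
Y_{M+Z}^\lambda\le Y_M^\lambda\exp\big(3c_0q\,|\ip\varphi{Z\varphi}|/D_M\big).
\]
Write $\varphi=\sqrt{D_M}\,x+g$, where $x=P_M\varphi/\sqrt{D_M}$ has norm at most $1$. As $D_M\ge rq$, the exponent is at most
\[
3c_0q\,|\ip x{Zx}|+6c_0\sqrt q\,|\ip{Zx}g|+(3c_0/r)\,|\ip g{Zg}|.
\]
The covariance of $g$ is at most $I$, and $Z$ has rank at most $r$ and norm at most $1$. Thus
\[
\E_ge^{12c_0\sqrt q|\ip{Zx}g|}\le2e^{72c_0^2q\|Zx\|^2},\qquad
\E_ge^{(6c_0/r)|\ip g{Zg}|}\le(1-12c_0/r)^{-r/2}\le2.
\]
By Cauchy--Schwarz and $36c_0^2\le3c_0$,
\[
\E_gY_{M+Z}^\lambda\le2\,Y_M^\lambda\,e^{u_x(Z)},\qquad u_x(Z)=3c_0q\big(|\ip x{Zx}|+\|Zx\|^2\big).
\]
So the inequality in (b) holds with $\Delta(Z)=\E[Y_M^\lambda(e^{u_x(Z)}-1)]/\omega_\lambda(M)$. This is an average of the functions $e^{u_x}-1$ over a distribution of $x$ that does not depend on $Z$. By Jensen's inequality it suffices to bound each of them in $L_2(\nu)$. For fixed $x$ and $k\ge2$, \eqref{e:hyp} gives $\int u_x^k\,d\nu\le q(6c_0k)^k$. Hence
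\[
\int(e^{u_x}-1)^2\,d\nu\le\sum_{k\ge2}\frac{2^k}{k!}\int u_x^k\,d\nu\le q\sum_{k\ge2}(12ec_0)^k\le q.
\]

(c) Jensen's inequality gives $\omega_{\lambda-2}(M)\le\omega_\lambda(M)/\|Y_M\|_{L_\lambda}^2$. So it suffices to show that $\|Y_M\|_{L_\lambda}\ge c\|N_M\|/r$. By the triangle inequality and H\"older's inequality,
\[
\|Y_M\|_{L_\lambda}\ge c_0\,\frac{\|\ip\varphi{N_M\varphi}\|_{L_{\lambda/2}}}{\|D_M\|_{L_\lambda}}.
\]
The moments of the chi-square distribution give $\|D_M\|_{L_\lambda}\le2rq+2\lambda\le8rq$. For the numerator, resample the coordinate $g_1$ of $\varphi$ along an eigenvector of $N_M$ whose eigenvalue has modulus $\|N_M\|$. With $g_1'$ an independent copy of $g_1$, the triangle inequality gives
\[
2\|\ip\varphi{N_M\varphi}\|_{L_{\lambda/2}}\ge\|N_M\|\,\|g_1^2-g_1'^2\|_{L_{\lambda/2}}=2\|N_M\|\,\|g_1\|_{L_{\lambda/2}}^2\ge cq\|N_M\|.
\]
The equality holds because $g_1-g_1'$ and $g_1+g_1'$ are independent.
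\end{proof}

\section{Identically Distributed Summands}\label{s:iid}

For i.i.d.\ summands, Lemma~\ref{l:scalar} shows that conditions (W2) and (W3) follow from information about fixed vectors.

\begin{proof}[Proof of Theorem~\ref{t:iid}]
Let $T_i=Z_i-Z_i'$, where the $Z_i'$ are independent copies, and let $T=\sum_iT_i$. By Jensen's and L\'evy's inequalities,
\begin{equation}\label{e:max}
\Big\|\max_i\|Z_i-\E Z_i\|\Big\|_{L_q}\le\Big\|\max_i\|T_i\|\Big\|_{L_q}\le2\|T\|_{L_q}\le4\|X\|_{L_q}.
\end{equation}
The other two terms of $B$ are at most $\|X\|_{L_q}$, which proves the lower bound.

For the upper bound, $\|X\|_{L_q}\le\|T\|_{L_q}$. The $T_i$ are symmetrically distributed and have rank at most $2r$. They satisfy (W1) with $W=2B$. For unit $x,y$ we have $\|\ip y{Tx}\|_{L_q}\le2B$. Averaging over random signs also gives
\[
\Big\|\sum_i\|T_ix\|^2\Big\|_{L_{q/2}}\le\|Tx\|_{L_q}^2\le4B^2,
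\]
and likewise for the transposes. By Lemma~\ref{l:scalar}, (W2) and (W3) hold with $W=8B$. Now apply Theorem~\ref{t:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sketch}]
Let $Z_i=b_ib_i^\top/m$. Clearly $J_q\le\|\widehat\Sigma-I\|_{L_q}$. Next,
\[
\E(\widehat\Sigma-I)^2=\frac1m\big(\E\|b\|^2bb^\top-I\big),\qquad\big\|\E\|b\|^2bb^\top\big\|\ge\frac{\E\|b\|^4}d\ge d\ge2.
\]
So $\sigma^2\le2\|\widehat\Sigma-I\|_{L_q}^2$ and $1/m\le\sigma$. By \eqref{e:max}, $R_q\le4\|\widehat\Sigma-I\|_{L_q}+1/m$. This proves the lower bound.

For the upper bound, let $f_x=\ip bx^2/m$ for a unit vector $x$. Apply Lemma~\ref{l:scalar}(ii) to the difference of two independent copies of $f_x$. By Jensen's inequality,
\begin{equation}\label{e:centered}
m\,\E|f_x-1/m|^k\le q(8kJ_q/q)^k\qquad(2\le k\le q).
\end{equation}
We now remove the centering. Let $P$ be a projection of rank two. The average of $\E\ip bx^4$ over the unit circle in its range is $\frac38\E\|Pb\|^4\ge\frac32$. So $\ip bx^2$ has variance at least $1/2$ for some $x$, and \eqref{e:centered} with $k=2$ gives $\sqrt{q/m}\le CJ_q$. Since $q\le m$, for $k\ge2$ we have
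\[
m^{1-k}\le q\big(\sqrt{q/m}\,/q\big)^k\le q(CJ_q/q)^k.
\]
Together with \eqref{e:centered}, this yields
\begin{equation}\label{e:raw}
m\,\E f_x^k\le q(C_1kJ_q/q)^k\qquad(2\le k\le q)
\end{equation}
for an absolute constant $C_1$.

Take $W=eC_1J_q+\sigma+R_q$. Then (W1) holds, and so does (W2) for $k=1$. Writing $Z=bb^\top/m$, we have
\begin{equation}\label{e:rankone}
|\ip y{Zx}|\le(f_x+f_y)/2,\qquad\|Zx\|^2=\|Z\|\,f_x.
\end{equation}
The first relation and \eqref{e:raw} give (W3). The second gives $\|\bar Zx\|^2\le eWf_x$, so \eqref{e:raw} also gives (W2) for $k\ge2$. Theorem~\ref{t:main} with $r=1$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:jl}]
Let $q$ be the even integer with $\log(1/\delta)\le q<\log(1/\delta)+2$. Then $\log d\le q\le m$, and $\sigma^2,R_q\le Kd/m\le\varepsilon^2$. By Theorem~\ref{t:sketch} and Markov's inequality, it suffices to show that $J_q\le C\varepsilon$.

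Fix a unit vector $x$. Let $\zeta_i=(\ip{b_i}x^2-\ip{b_i'}x^2)/m$, with independent copies $b_i'$, and let $S^*=\max_j|\sum_{i\le j}\zeta_i|$. The $\zeta_i$ are symmetric and bounded by $\varepsilon$. By the hypothesis and L\'evy's inequality,
\[
\Pb(S^*>2\varepsilon)\le4\delta/30\le e^{-q}.
\]
When the partial sums first exceed $3j\varepsilon$ in absolute value, they are at most $3j\varepsilon+\varepsilon$. To pass $3(j+1)\varepsilon$, they must then move by more than $2\varepsilon$. By induction, $\Pb(S^*>3j\varepsilon)\le e^{-jq}$. Therefore
\[
\E\big|\ip x{\widehat\Sigma x}-1\big|^q\le\E(S^*)^q\le(3\varepsilon)^q\Big(1+\sum_{j\ge1}\big((j+1)e^{-j}\big)^q\Big)\le2(3\varepsilon)^q.\qedhere
\]
\end{proof}

\section{Proofs of the Corollaries}\label{s:cor}

\subsection{Heavy-tailed covariance estimation}
\begin{proof}[Proof of Corollary~\ref{c:cov}]
Note that $K,L\ge1$. Let $R=Kd/m$, and let $q\ge2$ be even with $\log d\le q\le\log d+2$. With $f_x$ as above we have $f_x\le R$. So for $k\ge2$,
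\[
m\,\E f_x^k\le R^{k-1-\gamma}Lm^{-\gamma}\le L\,d^{-\gamma}R^{k-1}.
\]
Now $d^{-\gamma}\le e^2e^{-\gamma q}\le e^2(k/(\gamma q))^k$ and $R^{k-1}\le(\sqrt R+R)^k$. Hence $m\E f_x^k\le q(kW/q)^k$ with $W=e\sqrt L\,\gamma^{-1}(\sqrt R+R)$.

Since $\|bb^\top/m\|\le R\le W$, condition (W1) holds. The relations \eqref{e:rankone} give (W3), and (W2) for $k\ge2$. For $k=1$, the left side of (W2) is at most $R\le W^2$. Apply Theorem~\ref{t:main}.
\end{proof}

\subsection{Gaussian series}
\begin{proof}[Proof of Corollary~\ref{c:gauss}]
Let $q\ge2$ be even with $\log d\le q\le\log d+2$, and let $W=\sigma_G+\sigma_*\sqrt q$. Consider the summands $\theta_{ij}A_i/\sqrt n$ for $j\le n$, with independent signs $\theta_{ij}$. They satisfy (W2) for $k=1$ and (W3) for $k=2$. The left sides of all the other conditions tend to zero as $n\to\infty$, uniformly in $x$ and $y$. So Theorem~\ref{t:main} applies for large $n$. The central limit theorem and Fatou's lemma finish the proof.
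\end{proof}

\subsection{Sparse embeddings}
\begin{proof}[Proof of Corollary~\ref{c:nn}]
Let $p=s/m$, and let $u_j^\top$ be the rows of $U$. Let $\Xi,\Xi'$ be independent $m\times n$ matrices with i.i.d.\ entries, equal to $\pm1$ with probability $p/2$ each and to $0$ otherwise.

We first reduce to these matrices. Generate $S$ from $\Xi$ by keeping one uniformly chosen non-zero entry in each block of each column. If a block of $\Xi$ is zero, draw that block of $S$ independently. Then $\E[\Xi\mid S]=\kappa S$, where $\kappa=1-(1-p)^{1/p}\ge1-1/e$. The columns $S_j$ have squared norm $s$ and are generated independently. Therefore
\[
U^\top S^\top SU-sI=\sum_{j\ne j'}\ip{S_j}{S_{j'}}u_ju_{j'}^\top
=\kappa^{-2}\,\E\Big[\sum_{j\ne j'}\ip{\Xi_j}{\Xi_{j'}}u_ju_{j'}^\top\,\Big|\,S\Big].
\]
Jensen's inequality and the standard decoupling by a random bipartition of the columns (as in \cite{Coh16,CDD24}) give
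\[
\|U^\top S^\top SU-sI\|_{L_q}\le C\Big\|\sum_{i=1}^mZ_i\Big\|_{L_q},\qquad Z_i=(U^\top\xi_i)(U^\top\xi_i')^\top,
\]
where $\xi_i,\xi_i'$ are the rows of $\Xi,\Xi'$. The $Z_i$ are independent, centered, and of rank at most one.

We need two moment bounds for a row $\xi$:
\begin{equation}\label{e:sparse}
\E|\ip\xi{Ux}|^k\le p\,k^{k/2}\quad(k\ge2,\ \|x\|=1),\qquad
\E\|U^\top\xi\|^{2k}\le2^kpd\,(pd+3k)^{k-1}\quad(k\ge1).
\end{equation}
For even $k$, each non-zero term in the expansion of the first moment contains a factor $p$. So that moment is at most $p\,(k-1)!!$. Odd $k$ follows by Cauchy--Schwarz.

For the second bound, condition on the support of $\xi$ and replace its signs by Gaussians. This costs a factor at most $(\pi/2)^k$. The resulting Gaussian vector $G$ has covariance at most $I$, with trace $\tau=\sum_j\xi_j^2\|u_j\|^2$. Integration by parts gives $\E\|G\|^{2k}\le(\tau+2k-2)\E\|G\|^{2k-2}$, and so $\E\|G\|^{2k}\le\tau(\tau+2k)^{k-1}$. Since $\|u_j\|\le1$ and $\sum_j\|u_j\|^2=d$, we have $\E[\tau f(\tau)]\le pd\,\E f(\tau+1)$ for non-decreasing $f\ge0$. Iterating this inequality proves \eqref{e:sparse}.

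Let $q$ be even with $\log(d/\delta)\le q\le\log(d/\delta)+2$. Put $\Lambda=pd+2q$ and
\[
W=2e\big(s\sqrt{(d+q)/m}+\Lambda\big).
\]
By \eqref{e:sparse}, the left sides of (W1), (W2) and (W3) are at most
\[
2^qd\,\frac{s^2d}m\,\Lambda^{q-2},\qquad
\frac{s^2d}m\,\Lambda^{k-1}(4k)^k,\qquad
\frac{s^2}m\,k^k,
\]
respectively. Using $d\le e^q$ and $2q\le\Lambda$, all three conditions follow. Since $pd\le s\sqrt{d/m}$ for $m\ge d$, Theorem~\ref{t:main} yields
\[
\|(\Pi U)^\top\Pi U-I\|_{L_q}\le C\big(\sqrt{(d+q)/m}+q/s\big).
\]
Markov's inequality completes the proof.
\end{proof}

\section{Conclusions}

For a sketch with i.i.d.\ isotropic rows, the subspace embedding error at failure probabilities below $1/d$ is determined, up to constants, by the error on a single vector and by the lengths of the rows. The same principle holds for every i.i.d.\ sum of matrices of bounded rank.

Several questions remain. For summands that are not identically distributed, Theorem~\ref{t:main} is only an upper bound, and its conditions can be stronger than necessary. Extending Theorem~\ref{t:iid} to that case would include the Rademacher matrices studied by Lata\l a and \'Swi\k{a}tkowski \cite{LS22}, and would bear on general sketches with independent columns. We also do not know the optimal dependence on the rank $r$.

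\end{document}
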